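\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\x}{\times}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Exotic four-manifolds distinguished by slicing]{Exotic closed four-manifolds \\ distinguished by slicing knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

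\begin{abstract}
We show that the set of knots that are smoothly slice in a closed four-manifold can distinguish homeomorphic four-manifolds, with no condition imposed on the homology class of the disk. This answers a question of Manolescu, Marengon and Piccirillo. Our smallest examples have second Betti number one and fundamental group of order two. With infinite fundamental groups, we obtain arbitrarily many smooth structures with pairwise different sets of slice knots, and an exotic pair such that every knot is slice in one member while the trefoil is not slice in the other.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A knot $K\subset S^3=\partial B^4$ is \emph{slice} in a closed, connected, oriented, smooth four-manifold $X$ if it bounds a smoothly embedded disk in $X\setminus\Int B^4$. An old strategy for telling apart two homeomorphic four-manifolds, attributed to Casson, is to find a knot that is slice in exactly one of them. Manolescu, Marengon and Piccirillo \cite{MMP} asked whether this can ever succeed for closed four-manifolds; see also \cite{LP}. Our main result is that it can.

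\begin{thm}\label{thma}
There is a knot $K\subset S^3$ with the following property. For every positive $n\equiv 2 \pmod 4$, the knot $K$ is slice in $L_n\#\CP$, but there are infinitely many, pairwise non-diffeomorphic, smooth four-manifolds homeomorphic to $L_n\#\CP$ in which $K$ is not slice.
\end{thm}

Here $L_n$ is the spun lens space $L(n,1)$, a rational homology four-sphere with fundamental group $\Z_n$. Homeomorphisms, diffeomorphisms and embeddings of four-manifolds preserve orientations throughout.

Two weaker forms of the statement were known. In \cite{MMP}, the manifolds $K3\#\CPb$ and $3\CP\#20\CPb$ are distinguished by the knots that bound \emph{null-homologous} disks in them. Lidman and Piccirillo \cite{LP} dropped the condition on the disk, but also the homeomorphism: they found two four-manifolds with the same cohomology ring, in only one of which the figure-eight knot is slice. Whether those two are homeomorphic depends on a fundamental group calculation that remains unresolved \cite{Wuebben}. As far as we know, Theorem~\ref{thma} gives the first closed exotic pairs distinguished by slicing alone. (Exotic four-spheres, detected by Khovanov homology, have been announced in \cite{OpenAI}. We make no use of that work.)

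The difficulty is that a disk may represent any of infinitely many homology classes. On the indefinite manifolds where Seiberg-Witten theory usually operates, the adjunction inequality says little about classes of very negative square. We get around this with the idea behind the work of Baykur, Stipsicz and Szab\'o \cite{BSS}, which builds on \cite{LLP,SS}: construct an exotic manifold equivariantly, pass to the quotient, and use gauge theory only on the cover. The quotient can be definite with $b_2=1$. All of its classes but the generators are then divisible modulo torsion, and knot signatures rule them out. We construct knots for which a disk in a generator forces a connected sum decomposition, which is what the invariants of the cover forbid. The precise criterion is as follows.

\begin{thm}\label{thm:criterion}
There are knots $K_m$, $m\geq1$, with the following property. Let $X$ be a closed, connected, oriented, smooth four-manifold with intersection form $\langle 1\rangle$, and suppose that $\dim H_2(X;\F_p)<2m-1$ for every prime $p$. Then $K_m$ is slice in $X$ if and only if $X$ is diffeomorphic to $X'\#\CP$ for some $X'$.
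\end{thm}

For example, a homotopy $\CP$ in which $K_2$ is slice is the connected sum of $\CP$ and a homotopy four-sphere. Our exotic pairs all have non-trivial fundamental group, so we leave open:

\begin{question}
Can slicing distinguish two homeomorphic, closed, simply connected four-manifolds?
\end{question}

\smallskip
Replacing the involution by a reflection group, in the manner of Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}, costs a large fundamental group but gives much more control over the knots. Our last theorem shows how widely the set of slice knots can vary within one homeomorphism type.

\begin{thm}\label{thmb}
\begin{enumerate}
\item[(i)] There are homeomorphic, closed, oriented, smooth four-manifolds $M$ and $M'$ such that every knot is slice in $M'$, while neither trefoil is slice in $M$.
\item[(ii)] There are genus one knots $J_1,J_2,\ldots$, with $J_1$ the figure-eight knot, such that the following holds. For every $N$ there are pairwise homeomorphic, closed, oriented, smooth four-manifolds $M_S$, indexed by the subsets $S\subset\{1,\ldots,N\}$, such that for $i\leq N$ the knot $J_i$ is slice in $M_S$ if and only if $i\in S$.
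\end{enumerate}
\end{thm}

The homeomorphism type in (ii) depends on $N$, and the knot of Theorem~\ref{thma} does not separate the exotic manifolds there from one another. This suggests:

\begin{question}
Does some closed topological four-manifold carry infinitely many smooth structures with pairwise different sets of slice knots?
\end{question}

\medskip
\noindent\textit{Outline of the paper}: In \S\ref{sec:background} we prove the signature inequality we need, and state the results we use on fake projective planes, Stein domains and reflection groups. The knots $K_m$ are built in \S\ref{sec:knots}. Theorems~\ref{thma} and~\ref{thm:criterion} are proved in \S\ref{sec:proofA}, and Theorem~\ref{thmb} in \S\ref{sec:prescribe}.

\section{Background results}\label{sec:background}

Homology has integer coefficients unless we say otherwise. We write $U$ for the unknot and $-X$ for $X$ with the opposite orientation.

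\subsection{Slice knots and traces}\label{sec:traces} \

The \emph{trace} $T_n(K)$ is obtained by attaching an $n$--framed $2$--handle to $B^4$ along $K$. If $K$ bounds a disk in $X\setminus\Int B^4$, then the union of $B^4$ with a neighborhood of the disk is a copy of $T_n(K)$. Here $n=\alpha^2$, where $\alpha\in H_2(X)$ is the class of the disk capped off in $B^4$. Conversely, the core of the $2$--handle of an embedded trace is such a disk. So \emph{$K$ is slice in $X$ if and only if $T_n(K)$ embeds in $X$ for some $n$}. In particular, $K$ is slice in the usual sense if and only if $T_0(K)$ embeds in $S^4$. Some authors orient $S^3$ as the boundary of $X\setminus\Int B^4$; this replaces our knots by their mirrors.

Suppose that $K$ is obtained from $U$ by $(-1)$--surgery on an unknotted circle having linking number zero with $U$. A $(+1)$--framed $2$--handle on the dual circle undoes the surgery, so $T_0(K)$ embeds in $\CP$ with $\alpha=0$. In the same way, if $K$ is obtained by $k$ successive surgeries of this kind, then $T_0(K)$ embeds in $k\,\CP$. For $(+1)$--surgeries it embeds in $k\,\CPb$.

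\subsection{A signature inequality}\label{sec:signature} \

Let $\sigma_K(\omega)$ be the Levine-Tristram signature, with $\sigma_K(-1)=-2$ for the right-handed trefoil. Let $\Delta_K$ be the symmetrized Alexander polynomial with $\Delta_K(1)=1$. The Hermitian matrix defining $\sigma_K(\omega)$ from a genus $g$ Seifert surface has determinant $(-|1-\omega|^2)^g\Delta_K(\omega)$. Hence
\begin{equation}\label{eq:parity}
\Delta_K(\omega)<0 \ \Longrightarrow\ \sigma_K(\omega)\equiv2 \!\!\pmod 4,
\qquad\quad
\Delta_K=1\ \Longrightarrow\ \sigma_K=0 .
\end{equation}

The next inequality is of a type due to Viro \cite{Viro} and Gilmer \cite{Gilmer}; such bounds were applied to slicing in $\CP$ by Yasuhara \cite{Yasuhara}. We include a proof because we must allow torsion in $H_1(X)$.

\begin{proposition}\label{prop:signature}
Let $T_n(K)$ be embedded in a closed, connected, oriented, smooth four-manifold $X$, with class $\alpha$. Let $p$ be a prime dividing $\alpha\cdot x$ for all $x\in H_2(X)$. Then for $0<a<p$ and $\omega=e^{2\pi i a/p}$,
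\[
\Bigl|\,\sigma_K(\omega)+\frac{2a(p-a)}{p^2}\,n-\sigma(X)\Bigr|\ \leq\ \dim H_2(X;\F_p).
\]
\end{proposition}

\begin{proof}
Put $T=T_n(K)$ and $E=X\setminus\Int T$, and let $\mu\subset\partial E$ be a meridian of $K$. The group $H_2(X,E)\cong H_2(T,\partial T)\cong\Z$ is generated by the cocore, whose boundary is $\mu$, and the map $H_2(X)\to H_2(X,E)$ is $x\mapsto\alpha\cdot x$. So the order of $\mu$ in $H_1(E)$ is infinite or divisible by $p$. The group of roots of unity of $p$--power order is divisible. Therefore $\mu\mapsto\omega$ extends to a character $\varphi$ of $H_1(E)$ whose image is generated by a root of unity $\zeta$ of $p$--power order.

We use the surgery formula of Casson and Gordon \cite[Lemma~3.1]{CG}: if $W$ is a compact oriented four-manifold with boundary $S^3_n(K)$, and $\varphi$ is a finite order character of $H_1(W)$ with $\varphi(\mu)=\omega$, then its twisted signature satisfies
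\[
\sigma_\varphi(W)-\sigma(W)=\sigma_K(\omega)-\sgn(n)+\frac{2a(p-a)}{p^2}\,n .
\]
Take $W=-E$. Since $\sigma(X)=\sigma(E)+\sgn(n)$, the left side of the claimed inequality equals $|\sigma_\varphi(E)|$, which is at most $\dim H_2(E;\C_\varphi)$.

The twisted cellular chain complex of $E$ is defined over $\Z[\zeta]$, and its reduction modulo $1-\zeta$ is the ordinary chain complex over $\F_p$. Ranks of matrices do not increase under this reduction, so $\dim H_2(E;\C_\varphi)\leq\dim H_2(E;\F_p)$. Finally, $H_3(X,E;\F_p)\cong H^1(T;\F_p)=0$, so $H_2(E;\F_p)$ injects into $H_2(X;\F_p)$.
\end{proof}

\subsection{Irreducible fake projective planes}\label{sec:fpp} \

A smooth four-manifold is \emph{irreducible} if each of its smooth connected sum decompositions has a homotopy four-sphere as a summand. The following is \cite[Theorem~1.3]{BSS} for the groups $\Z_{n/2}\x\Z_2$. The case $n=2$ is due to Stipsicz and Szab\'o \cite{SS}.

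\begin{thm}[\cite{SS,BSS}]\label{thm:fpp}
For every positive $n\equiv2\pmod4$ there are infinitely many, pairwise non-diffeomorphic, irreducible, closed, oriented, smooth four-manifolds with fundamental group $\Z_n$ and intersection form $\langle1\rangle$.
\end{thm}

Up to orientation, these are quotients by free involutions of exotic copies of $\CP\#3\CPb$, summed with a rational homology four-sphere when $n>2$. Modulo torsion, the cover has just two Seiberg-Witten basic classes. An exceptional sphere in the quotient would lift to two disjoint ones, and the blow-up formula would then give at least four.

By Hambleton and Kreck \cite{HK}, closed, oriented, smooth four-manifolds with the same finite cyclic fundamental group and isomorphic odd intersection forms are homeomorphic. So every manifold in Theorem~\ref{thm:fpp} is homeomorphic to $L_n\#\CP$.

\subsection{Surfaces in Stein domains}\label{sec:stein} \

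A $2$--handle attached to a Stein domain along a Legendrian knot, with framing $\tb-1$, yields a Stein domain. Its first Chern class is computed by rotation numbers; see \cite[Chapter~11]{GS}. We need two standard forms of the adjunction inequality.

\begin{proposition}[\cite{LM1,LM2,OS}]\label{prop:adjunction}
Let $Z$ be a compact Stein surface.
\begin{enumerate}
\item[(a)] If $\Sigma\subset Z\#k\,\CPb$ is a smoothly embedded torus whose class has component $\alpha$ in $H_2(Z)$, then $[\Sigma]^2+|\langle c_1(Z),\alpha\rangle|\leq0$.
\item[(b)] A smoothly embedded sphere that is non-zero in $H_2(Z;\Q)$ has negative self-intersection.
\end{enumerate}
\end{proposition}

For (a), one embeds $Z$ in a closed K\"ahler surface with $b_2^+>1$ \cite{LM1}, blows up, and applies the adjunction inequality for manifolds of simple type, which in positive genus holds for any self-intersection \cite{OS}. For (b), see \cite{LM2}.

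\subsection{An equivariant construction via reflections}\label{sec:davis} \

Let $W$ be a compact, connected, oriented, smooth four-manifold with connected boundary, and fix a flag triangulation of $\partial W$. Davis' construction \cite{Davis} reflects $W$ repeatedly across the dual $3$--cells. It produces a smooth open four-manifold $D(W)$, tiled by copies of $W$ and $-W$, with an action of a right-angled Coxeter group. Let $M(W)$ be the quotient by the commutator subgroup. The following properties are established in \cite[\S3 and \S4]{DHHRS}.

\begin{proposition}[\cite{Davis,DHHRS}]\label{prop:davis}
The space $M(W)$ is a closed, connected, oriented, smooth four-manifold containing $W$, and $D(W)\to M(W)$ is a covering. A homeomorphism $W\to W'$ that is the identity near a common boundary induces a homeomorphism $M(W)\to M(W')$. Every compact subset of $D(W)$ lies in the interior of a submanifold PL homeomorphic to a finite boundary sum of copies of $W$ and $-W$.
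\end{proposition}

\begin{lemma}\label{lem:lift}
If $K$ is slice in $M(W)$, then some $T_n(K)$ embeds smoothly in a finite boundary sum of copies of $W$ and $-W$.
\end{lemma}

\begin{proof}
A trace is compact and simply connected, so its embedding lifts to $D(W)$ and lands in the interior of one of the submanifolds above. PL homeomorphic smooth four-manifolds are diffeomorphic.
\end{proof}

\section{Knots with large signature and reducible trace}\label{sec:knots}

Let $\Omega$ be the set of roots of unity of prime order on the arc $\{e^{i\theta}\mid 2\pi/3\leq\theta\leq\pi\}$. For every prime $p$ it contains $e^{2\pi ia/p}$ with $a=\lfloor p/2\rfloor$. This section is devoted to the following.

\begin{thm}\label{thm:knots}
For every $m\geq1$ there is a knot $K_m$ such that
\begin{enumerate}
\item[(a)] $T_1(K_m)$ is diffeomorphic to $T_1(J)$ for some slice knot $J$, and
\item[(b)] $\sigma_{K_m}(\omega)=2m$ for all $\omega\in\Omega$.
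\end{enumerate}
\end{thm}

Non-slice knots satisfying (a) go back to Akbulut \cite{Akbulut77}. Our task is to control the signatures, for which we use the dualizable patterns of Brakes \cite{Brakes}; see also \cite{MP}.

\subsection{Dualizable patterns} \

Let $V=S^1\x D^2$, with core $c$, and regard $S^1\x S^2$ as the double of $V$. A \emph{pattern} is an oriented knot $P\subset V$ homologous to $c$. We write $P(J)$ for the untwisted satellite of a knot $J$, and $P_k$ for the pattern obtained by giving $V$ a total of $k$ right-handed full twists. By Litherland's formula \cite{Litherland},
\begin{equation}\label{eq:satellite}
\sigma_{P(J)}(\omega)=\sigma_{P(U)}(\omega)+\sigma_J(\omega)\qquad\text{for }\omega\in\Omega .
\end{equation}
Frame each pattern $Q$ by the Seifert framing of $Q(U)$, and let $P\circ Q$ be the result of placing $P$ in the framed neighborhood of $Q$. Then $(P\circ Q)(J)=P(Q(J))$. Twisting $V$ changes this framing by $k$, so
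\begin{equation}\label{eq:twist}
(P\circ Q)_k=P_k\circ Q_k .
\end{equation}

\begin{definition}
A pattern $P$ is \emph{dualizable} if some diffeomorphism of $S^1\x S^2$ carries $P$ to $c$.
\end{definition}

\begin{lemma}\label{lem:closure}
If $P$ and $Q$ are dualizable, then so is $P\circ Q$. The same holds for the pattern $P\#J$ obtained by tying any knot $J$ locally into $P$.
\end{lemma}

\begin{proof}
A diffeomorphism carrying $Q$ to $c$ can be chosen to carry a neighborhood of $Q$ to $V$. It takes $P\circ Q$ to the image of $P$ under a diffeomorphism of $V$, and the latter extends to the double. This proves the first claim. The pattern $c\#J$ is isotopic to $c$ in $S^1\x S^2$ by the light bulb trick, and $P\#J=(c\#J)\circ P$.
\end{proof}

The next lemma is the usual way of getting knots with a common trace from such a pattern; cf.~\cite{MP}.

\begin{lemma}\label{lem:trace}
If $P$ is dualizable and $P(U)$ is slice, then $T_1(P_1(U))\cong T_1(J)$ for a slice knot $J$.
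\end{lemma}

\begin{proof}
Draw $S^1\x B^3$ as a dotted circle with exterior $V$. Let $Y_f$ be obtained by attaching a $0$--framed $2$--handle along $P$ and an $f$--framed $2$--handle along a small meridian $c'$ of the dotted circle. Cancelling the $1$--handle against $c'$ puts $f$ full twists into the strands of $P$ and changes its framing to $f$; see \cite[\S5.4]{GS}. Thus $Y_f\cong T_f(P_f(U))$.

Every diffeomorphism of $S^1\x S^2$ extends over $S^1\x B^3$ \cite{Gluck}. As $P$ is dualizable, the $1$--handle therefore also cancels against $P$. This turns $c'$ into a knot $J\subset S^3$ that does not depend on $f$. Hence $Y_f\cong T_f(J)$, where the framing is determined by the intersection form. For $f=0$ we see that $T_0(J)\cong T_0(P(U))$ embeds in $S^4$, so $J$ is slice. Now take $f=1$.
\end{proof}

\subsection{A pattern whose signature jumps under twisting} \

\begin{lemma}\label{lem:pattern}
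There is a dualizable pattern $Q$ with $\sigma_{Q(U)}(\omega)=0$ and $\sigma_{Q_1(U)}(\omega)=2$ for all $\omega\in\Omega$.
\end{lemma}

\begin{proof}
Let $A\cong T^2\x[0,1]$ be the exterior of $c$ in $V$. Its fundamental group is generated by the meridian $t$ and the longitude $s$. In one meridional disk of $V$ take two concentric circles $\ell_0\subset T^2\x\{1/4\}$ and $\ell_1\subset T^2\x\{3/4\}$, with $\ell_0$ the inner one. Orient them as the boundary of the annulus between them. We consider knots $\eta\subset A$ obtained by joining $\ell_0$ to $\ell_1$ with a band whose interior lies in $T^2\x(1/4,3/4)$.

\smallskip
\noindent\textit{Every such $\eta$ gives a dualizable pattern.}
The circle $\ell_0$ bounds a disk in $V$ on its inner side, away from the interior of the band. Retracting this disk along the band isotopes $\eta$ in $V$ to $\ell_1$, which bounds a disk in $V$. So $(-1)$--surgery on $\eta$ returns $V$, by a diffeomorphism that is the identity on $\partial V$. Let $Q\subset V$ be the image of $c$. It is again homologous to $c$.

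In the same way, $\ell_1$ bounds a disk on its outer side in the exterior of $c$ in $S^1\x S^2$, and so $\eta$ is unknotted in this exterior too. The two Seifert framings of $\eta$ agree, as both are its Seifert framing in $S^1\x S^2$. The surgery therefore does not change the pair $(S^1\x S^2,c)$ up to diffeomorphism, and $Q$ is dualizable.

\smallskip
\noindent\textit{The choice of the band.}
For $\eta$ null-homotopic in $A$, choose a lift $\widetilde\eta$ to the universal cover $\R^2\x[0,1]$, and let $\widetilde\eta'$ be the adjacent lift of the $(-1)$--framed push-off. Set
\[
\lambda(t,s)=\sum_{g\in\pi_1(A)}\lk(\widetilde\eta,\,g\widetilde\eta')\,g\ \in\ \Z[t^{\pm1},s^{\pm1}],
\qquad z(x)=2-x-x^{-1}.
\]
The constant coefficient of $\lambda$ is determined by the others, since $\lambda(1,1)=-1$.

Start with a straight radial band inside the annulus between $\ell_0$ and $\ell_1$. Then $\eta$ bounds the rest of the annulus, which is a disk in $A$, so $\lambda=-1$. Between its two passages along the band, $\eta$ runs once around $t$. Hence the two edges of a lifted band lie on lifts of $\eta$ that differ by $t$, and they are oppositely oriented. This remains true after any homotopy of the band. Counting crossing changes between lifts, we find the effect of two moves.
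\begin{itemize}
\item A full twist of the band changes $\lambda$ by $\pm z(t)$.
\item Dragging a piece of the band once around $s$ and passing it through the band changes $\lambda$ by $\pm(1-t)(1-t^{-1})(s+s^{-1})=\pm z(t)(s+s^{-1})$.
\end{itemize}
Either sign can be achieved in each move, by choosing the handedness of the twist or of the clasp. Two twists and one clasp give a band with
\[
\lambda(t,s)=-1+z(t)z(s).
\]
We define $Q$ using this band.

\smallskip
\noindent\textit{The signatures.}
Embed $V$ in $S^3$ as an unknotted solid torus with $k$ twists. Then $Q_k(U)$ is obtained from the unknot $c$ by $(-1)$--surgery on $\eta$, which is unknotted and has linking number zero with $c$. In $H_1(S^3\setminus c)$ we have $s=t^k$. The infinite cyclic cover of the exterior of $Q_k(U)$ is obtained from that of $c$ by surgery on the lifts of $\eta$. So the Alexander module is presented by $\lambda(t,t^k)$, as in \cite[\S7C]{Rolfsen}. Thus
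\[
\Delta_{Q(U)}=1,\qquad \Delta_{Q_1(U)}(t)=1-z(t)^2 .
\]
For $\omega\in\Omega$ we have $3\leq z(\omega)\leq4$. By \eqref{eq:parity}, $\sigma_{Q(U)}(\omega)=0$ and $\sigma_{Q_1(U)}(\omega)\equiv2\pmod4$. By \S\ref{sec:traces}, $T_0(Q_1(U))$ embeds in $\CP$ with class zero, so Proposition~\ref{prop:signature} gives $|\sigma_{Q_1(U)}(\omega)-1|\leq1$. Hence $\sigma_{Q_1(U)}(\omega)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Let $Q^m$ be the $m$--fold composite of the pattern of Lemma~\ref{lem:pattern}, and let $R$ be the reversed mirror image of $Q^m(U)$. The pattern $P=Q^m\#R$ is dualizable by Lemma~\ref{lem:closure}, and $P(U)=Q^m(U)\#R$ is slice. Define $K_m=P_1(U)$. Then (a) follows from Lemma~\ref{lem:trace}. By \eqref{eq:twist} we have $K_m=(Q_1)^m(U)\#R$. By \eqref{eq:satellite}, the signatures of these two summands on $\Omega$ are $2m$ and $0$, which gives (b).
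\end{proof}

\section{Proof of Theorem~\ref{thma}}\label{sec:proofA}

We first prove the criterion, using the knots of Theorem~\ref{thm:knots}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $J$ be a slice knot with $T_1(K_m)\cong T_1(J)$. Tubing a slice disk for $J$ to a projective line gives a disk in $\CP\setminus\Int B^4$ whose class has square one. So $T_1(J)$ embeds in $\CP$, and it misses a ball there. Hence $K_m$ is slice in every manifold of the form $X'\#\CP$.

Conversely, suppose that $K_m$ is slice in $X$, with class $\alpha$. Let $h$ generate $H_2(X)$ modulo torsion and put $d=\alpha\cdot h$, so that $\alpha^2=d^2$. Assume that $d\neq\pm1$. Then some prime $p$ divides $d$, and so divides $\alpha\cdot x$ for every $x\in H_2(X)$. Proposition~\ref{prop:signature} with $a=\lfloor p/2\rfloor$ gives
\[
2m-1\ \leq\ 2m+\frac{2a(p-a)}{p^2}\,d^2-1\ \leq\ \dim H_2(X;\F_p),
\]
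contrary to the hypothesis.

Therefore $d=\pm1$, and $T_1(K_m)\cong T_1(J)$ embeds in $X$. A slice disk for $J$ in the $0$--handle and the core of the $2$--handle form a smoothly embedded sphere of square $+1$. Its neighborhood is a punctured $\CP$, so $X\cong X'\#\CP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma}]
Take $K=K_3$. If $X$ has fundamental group $\Z_n$ and intersection form $\langle1\rangle$, then $\chi(X)=3$, and
\[
\dim H_2(X;\F_p)=1+2\dim H_1(X;\F_p)\leq3<2\cdot3-1
\]
for every prime $p$. So Theorem~\ref{thm:criterion} applies to $X$. In particular, $K$ is slice in $L_n\#\CP$.

Now let $X$ be one of the manifolds of Theorem~\ref{thm:fpp}, which are all homeomorphic to $L_n\#\CP$. If $K$ were slice in $X$, we would have $X\cong X'\#\CP$ with $\pi_1(X')=\Z_n$. Neither summand is a homotopy four-sphere, and this contradicts the irreducibility of $X$.
\end{proof}

\begin{remark}
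Theorem~\ref{thm:criterion} makes no assumption on the fundamental group. If $X$ is any irreducible, non-simply connected, closed four-manifold with intersection form $\langle1\rangle$, then $K_m$ is not slice in $X$ for all large $m$. This covers all the fake projective planes of \cite{BSS}.
\end{remark}

\section{Prescribing the slice knots}\label{sec:prescribe}

We now prove Theorem~\ref{thmb}. Once more the obstruction is found in a cover, this time through Lemma~\ref{lem:lift}. The tiles of that cover occur with both orientations, so we need building blocks that obey an adjunction inequality with both orientations.

\subsection{The building blocks} \

Akbulut's cork $C$ \cite{Akbulut91} is the contractible manifold given by a certain link $A_1\cup A_2$ of two unknots with linking number one, with a dot on $A_1$ and framing $0$ on $A_2$. Exchanging the dot and the zero gives a contractible manifold $C'$ with the same boundary. Let $\gamma$ be a meridian of $A_1$. We use the following facts.
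\begin{enumerate}
\item[(C1)] $C$ has a Stein structure for which $\gamma$ has a Legendrian representative with $\tb=0$ \cite{AM}.
\item[(C2)] $\gamma$ bounds a smooth disk in $C'$, namely the cocore of the $2$--handle.
\item[(C3)] Both $C\cup-C'$ and $C'\cup-C'$ are diffeomorphic to $S^4$.
\end{enumerate}
To see (C3), note that gluing on $-C'$ adds a $0$--framed $2$--handle along $\gamma$, a $3$--handle and a $4$--handle. In the first case $\gamma$ cancels the $1$--handle. In the second, slides over $\gamma$ turn $A_1$ into a meridian of $A_2$, and these two cancel. Either way a $0$--framed unknot remains, and it cancels the $3$--handle.

Let $L=\bigcup L^i$ be an oriented link in $S^3$ with framings $n_i$, and let $Z_L$ be the result of attaching $2$--handles to $B^4$ along it. Fix $r,r'\geq0$. For each $i$, take the boundary sum of $B^4$ with $r$ new copies of $C$ and $r'$ new copies of $-C$, and replace $L^i$ by its connected sum with the curves $\gamma$ in these copies. Then attach $2$--handles along the new link, with framings $n_i$ relative to the Seifert framings. We call the result $Z_L(r,r')$. Using $C'$ in place of $C$ gives $Z'_L(r,r')$.

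These manifolds are simply connected. Their second homology has a basis $\{e_i\}$ given by the handles, with the same intersection form as $Z_L$. For $r'=0$ this is a version of the $W$--moves of Akbulut and Yasui \cite{AY}. What we add is the simultaneous use of the move and its mirror image.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] There is a homeomorphism $Z_L(r,r')\to Z'_L(r,r')$ that is the identity near the boundary.
\item[(b)] $Z_L$ embeds in $Z'_L(r,r')$.
\item[(c)] $Z_L(r,r')$ embeds in $Z_L(r,0)$, and both $Z_L(r,r')$ and $Z'_L(r,r')$ embed in $Z_L$. These embeddings preserve the classes $e_i$.
\item[(d)] Suppose that $L$ has a Legendrian representative with $\tb(L^i)+r\geq n_i+2$ for all $i$. If $\Sigma\subset Z_L(r,0)\#k\,\CPb$ is a smoothly embedded torus whose class has component $\sum a_ie_i$ in $H_2(Z_L(r,0))$, then
\[
[\Sigma]^2+\sum|a_i|\leq0 .
\]
\end{enumerate}
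\end{lemma}

\begin{proof}
(a) By Freedman \cite{Freedman}, the identity of a boundary collar extends to a homeomorphism $C\to C'$.

(b) By (C2), the new link is concordant to a copy of $L$ on the boundary of a smaller ball inside $B^4$. This ball, together with a neighborhood of the concordance and of the cores of the handles, is a copy of $Z_L$.

(c) In either four-sphere of (C3), remove a small ball centered at a point of the slice disk for $\gamma$ in $-C'$. This embeds $C$, respectively $C'$, in $B^4$, with an annulus in the complement running from $\gamma$ to an unknot in $\partial B^4$. Do the same for the mirror images. Now choose any collection of the cork summands, and form boundary sums of these embeddings along arcs in the annuli. The boundary sum containing the chosen summands then embeds in the one without them, and the two attaching links are concordant in the complement. As in (b), the embedding extends over the $2$--handles.

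(d) Legendrian connected sum adds Thurston-Bennequin invariants and then adds one. By (C1), the $i$-th attaching circle of $Z_L(r,0)$ therefore has a Legendrian representative with invariant $\tb(L^i)+r$, and with some rotation number $\rho_i$. Stabilize it $k_i=\tb(L^i)+r-n_i-1\geq1$ times, always with the same sign $\epsilon_i$. For every choice of the signs, this gives a Stein structure with $\langle c_1,e_i\rangle=\rho_i+\epsilon_ik_i$. Choose the signs so that $\epsilon_ia_i=|a_i|$, and then reverse all of them. The two values of $c_1$ on $\sum a_ie_i$ differ by $2\sum k_i|a_i|$, so one of them has absolute value at least $\sum|a_i|$. Now apply Proposition~\ref{prop:adjunction}(a).
\end{proof}

\subsection{First construction} \

\begin{proof}[Proof of Theorem~\ref{thmb}(i)]
Let $H$ be the $0$--framed Hopf link, so that $Z_H$ is a punctured $S^2\x S^2$. Set
\[
M=M(Z_H(3,3)),\qquad M'=M(Z'_H(3,3)).
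\]
These are homeomorphic by Lemma~\ref{lem:blocks}(a) and Proposition~\ref{prop:davis}. By Lemma~\ref{lem:blocks}(b), $M'$ contains $Z_H$. Every knot is slice in $S^2\x S^2$ \cite{Norman}, and hence in $M'$.

Suppose that a trefoil $K$ is slice in $M$. By Lemma~\ref{lem:lift}, some $T_n(K)$ embeds in a boundary sum $Y$ of copies of $\pm Z_H(3,3)$. Reversing orientation mirrors the link and exchanges $C$ with $-C$. So $Y$ and $-Y$ are both of the form $Z_L(3,3)$, with $L$ a split union of $0$--framed Hopf links. Such a link has a Legendrian representative all of whose components have $\tb=-1$. By Lemma~\ref{lem:blocks}(c), each of $\pm Y$ embeds in a Stein domain $Z_L(3,0)$ to which Lemma~\ref{lem:blocks}(d) applies.

As $K$ has genus one, the class $\sum a_ie_i$ of the trace is represented by a torus. Using the two orientations in turn, we get
\[
n+\sum|a_i|\leq0\qquad\text{and}\qquad -n+\sum|a_i|\leq0 .
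\]
So all $a_i$ vanish and $n=0$. Since $-T_0(K)$ is the $0$--trace of the mirror of $K$, the $0$--trace of the left-handed trefoil embeds in $Y$ or in $-Y$, and hence in a Stein domain $Z$.

Remove from $Z$ the $0$--handle of this trace, along with a neighborhood of an arc that joins it to $\partial Z$ and misses the core disk. What remains is diffeomorphic to $Z$. In it, the core disk bounds a right-handed trefoil contained in a ball in $\partial Z$, and induces the Seifert framing on it. This knot has a Legendrian representative with $\tb=1$, so attaching a $0$--framed handle along it gives another Stein domain. The disk and the core of the new handle form a sphere of square zero. It meets the cocore once, so it is non-zero in rational homology. This contradicts Proposition~\ref{prop:adjunction}(b).
\end{proof}

\subsection{Second construction} \

Here we allow some of the traces to survive, and we need to know which knots can be sliced with their help. Write $\det K=|\Delta_K(-1)|$. The following is a variant of the Fox-Milnor condition, close to arguments used for shake concordance \cite{CR}.

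\begin{lemma}\label{lem:det}
Let $L$ be a split union of $0$--framed knots $L^\nu$. If $T_0(K)$ embeds in $Z_L$ with class $\sum a_\nu e_\nu$, then
\[
\det K=\prod_\nu(\det L^\nu)^{a_\nu}\quad\text{in }\ \Q^*/(\Q^*)^2 .
\]
\end{lemma}

\begin{proof}
Isotope the $0$--handle of $T_0(K)$ to a smaller concentric ball in the $0$--handle of $Z_L$. By transversality to the cocores, we may assume that the core disk of $T_0(K)$ meets the $2$--handles of $Z_L$ in parallel copies of their cores. The rest of this disk is a connected planar surface $G\subset S^3\x[0,1]$. It runs from $K$ to a link of $0$--framed parallel copies of the $L^\nu$, with algebraic count $a_\nu$. This link bounds a disjoint union $F'$ of parallel copies of Seifert surfaces of the $L^\nu$.

Let $F$ be a Seifert surface for $K$. The closed surface $F\cup G\cup F'$ has first homology $H_1(F)\oplus H_1(F')$, and it bounds an oriented three-manifold in $S^3\x[0,1]$. As for a concordance \cite{Levine}, the difference of the Seifert forms of $F$ and $F'$ vanishes on the half-dimensional subspace that dies in the rational homology of this three-manifold. So the determinants of the two symmetrized forms agree up to sign and squares.

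Joining adjacent components of $F'$ by bands does not change its Seifert form. The result is a Seifert surface for a connected sum of satellites of the $L^\nu$, with winding numbers $a_\nu$, whose patterns are unknotted in $S^3$. This knot has Alexander polynomial $\prod\Delta_{L^\nu}(t^{a_\nu})$. Evaluating at $t=-1$ gives the claim.
\end{proof}

For $b\geq1$, let $J(b)$ be the boundary of the plumbing of two unknotted bands with $b$ and $-b$ full twists. It has genus one and determinant $4b^2+1$, and $J(1)$ is the figure-eight knot. Untwisting either band unknots it. By \S\ref{sec:traces}, $T_0(J(b))$ embeds in both $b\,\CP$ and $b\,\CPb$. Equivalently,
\begin{equation}\label{eq:both}
T_0(J(b))\ \text{ and }\ -T_0(J(b))\ \text{ both embed in }\ b\,\CPb .
\end{equation}

We set $J_i=J(b_i)$, where $b_1=1$ and the other $b_i$ are chosen inductively. Take a prime $q\equiv1\pmod4$ that divides none of the earlier determinants, and choose $b_i$ with $q\mid 4b_i^2+1$. Replacing $b_i$ by $b_i+q$ if necessary, we may assume that $q^2\nmid4b_i^2+1$. The numbers $\det J_i$ are then linearly independent in the $\F_2$--vector space $\Q^*/(\Q^*)^2$.

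\begin{proof}[Proof of Theorem~\ref{thmb}(ii)]
Give each $J_i$ the framing $0$, and fix $r$ so large that Lemma~\ref{lem:blocks}(d) applies to $J_1,\ldots,J_N$. Let $W_S$ be the boundary sum of the manifolds $Z'_{J_i}(r,0)$ for $i\in S$ and $Z_{J_i}(r,0)$ for $i\notin S$, and put $M_S=M(W_S)$. By Lemma~\ref{lem:blocks}(a) and Proposition~\ref{prop:davis}, the $M_S$ are pairwise homeomorphic. By Lemma~\ref{lem:blocks}(b), $J_i$ is slice in $M_S$ when $i\in S$.

Conversely, suppose that $J_i$ is slice in $M_S$. By Lemma~\ref{lem:lift}, a trace of $J_i$ embeds in a boundary sum $Y=\natural_\nu Y_\nu$, where each $Y_\nu$ is one of the summands of $W_S$, with one of its orientations. Say that $Y_\nu$ is built on the knot $J_{j(\nu)}$. The intersection form of $Y$ vanishes, so the trace is $T_0(J_i)$. Its class $\sum a_\nu e_\nu$ is represented by a torus of square zero.

We claim that $a_\nu=0$ whenever $j(\nu)\notin S$. After reversing the orientation of $Y$ if necessary, we have $Y_\nu=Z_{J_{j(\nu)}}(r,0)$. By Lemma~\ref{lem:blocks}(c) and \eqref{eq:both}, each of the other summands embeds in a connected sum of copies of $\CPb$. Hence $Y$ embeds in $Y_\nu\#k\,\CPb$ for some $k$, and the class of the torus has component $a_\nu e_\nu$ in $H_2(Y_\nu)$. Lemma~\ref{lem:blocks}(d) gives $a_\nu=0$.

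By Lemma~\ref{lem:blocks}(c) again, $Y$ embeds in $Z_L$, preserving the classes $e_\nu$, where $L$ is a split union of the knots $J_{j(\nu)}$ or their mirrors. Lemma~\ref{lem:det} and the claim show that, modulo squares, $\det J_i$ is a product of numbers $\det J_j$ with $j\in S$. By their independence, $i\in S$.
\end{proof}

\begin{remark}
Both obstructions take place in the cover $D(W)$. The commutator subgroup in \S\ref{sec:davis} can therefore be replaced by any torsion-free subgroup of finite index. With the subgroups chosen by Baykur in \cite{Baykur}, the same proofs give non-orientable manifolds with the slicing properties of Theorem~\ref{thmb}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Akbulut77} S. Akbulut, \emph{On 2-dimensional homology classes of 4-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{82} (1977), 99--106.

\bibitem{Akbulut91} S. Akbulut, \emph{A fake compact contractible 4-manifold}, J. Differential Geom. \textbf{33} (1991), 335--356.

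\bibitem{AM} S. Akbulut and R. Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. \textbf{21} (1997), 47--53.

\bibitem{AY} S. Akbulut and K. Yasui, \emph{Cork twisting exotic Stein 4-manifolds}, J. Differential Geom. \textbf{93} (2013), 1--36.

\bibitem{Baykur} R. \.{I}. Baykur, \emph{Exotic smooth structures on nonorientable 4-manifolds}, arXiv:2611.21967.

\bibitem{BSS} R. \.{I}. Baykur, A. I. Stipsicz and Z. Szab\'o, \emph{Smooth structures on four-manifolds with finite cyclic fundamental groups}, arXiv:2406.09007.

\bibitem{Brakes} W. R. Brakes, \emph{Manifolds with multiple knot-surgery descriptions}, Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980), 443--448.

\bibitem{CG} A. J. Casson and C. McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. \textbf{32}, Part 2, Amer. Math. Soc., 1978, 39--53.

\bibitem{CR} T. D. Cochran and A. Ray, \emph{Shake slice and shake concordant knots}, J. Topol. \textbf{9} (2016), 861--888.

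\bibitem{Davis} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. (2) \textbf{117} (1983), 293--324.

\bibitem{DHHRS} M. Davis, K. Hayden, J. Huang, D. Ruberman and N. Sunukjian, \emph{Exotic aspherical 4-manifolds}, Ann. of Math. (2) \textbf{204} (2026), 777--794.

\bibitem{Freedman} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{Gilmer} P. M. Gilmer, \emph{Configurations of surfaces in 4-manifolds}, Trans. Amer. Math. Soc. \textbf{264} (1981), 353--380.

\bibitem{Gluck} H. Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem{HK} I. Hambleton and M. Kreck, \emph{Cancellation, elliptic surfaces and the topology of certain four-manifolds}, J. Reine Angew. Math. \textbf{444} (1993), 79--100.

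\bibitem{LLP} A. S. Levine, T. Lidman and L. Piccirillo, \emph{New constructions and invariants of closed exotic 4-manifolds}, arXiv:2307.08130.

\bibitem{Levine} J. Levine, \emph{Knot cobordism groups in codimension two}, Comment. Math. Helv. \textbf{44} (1969), 229--244.

\bibitem{LP} T. Lidman and L. Piccirillo, \emph{Distinguishing closed 4-manifolds by slicing}, arXiv:2505.14387.

\bibitem{LM1} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg-Witten invariants}, Invent. Math. \textbf{129} (1997), 509--525.

\bibitem{LM2} P. Lisca and G. Mati\'c, \emph{Stein 4-manifolds with boundary and contact structures}, Topology Appl. \textbf{88} (1998), 55--66.

\bibitem{Litherland} R. A. Litherland, \emph{Signatures of iterated torus knots}, Lecture Notes in Math. \textbf{722}, Springer, 1979, 71--84.

\bibitem{MMP} C. Manolescu, M. Marengon and L. Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, Math. Ann. \textbf{390} (2024), 1481--1506.

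\bibitem{MP} A. N. Miller and L. Piccirillo, \emph{Knot traces and concordance}, J. Topol. \textbf{11} (2018), 201--220.

\bibitem{Norman} R. A. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. \textbf{7} (1969), 143--147.

\bibitem{OpenAI} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, 2026.

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. (2) \textbf{151} (2000), 93--124.

\bibitem{Rolfsen} D. Rolfsen, \emph{Knots and links}, Publish or Perish, 1976.

\bibitem{SS} A. I. Stipsicz and Z. Szab\'o, \emph{Definite four-manifolds with exotic smooth structures}, arXiv:2310.16156.

\bibitem{Viro} O. Ya. Viro, \emph{Placements in codimension 2, and boundary} (Russian), Uspekhi Mat. Nauk \textbf{30} (1975), 231--232.

\bibitem{Wuebben} B. J. Wuebben, \emph{Toward an exotic $S^2\x S^2$ and an exotic $\CP\#\CPb$}, arXiv:2608.17267.

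\bibitem{Yasuhara} A. Yasuhara, \emph{On slice knots in the complex projective plane}, Rev. Mat. Univ. Complut. Madrid \textbf{5} (1992), 255--276.

\end{thebibliography}

\end{document}
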